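\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}\newcommand{\bB}{\mathbf B}\newcommand{\bT}{\mathbf T}
\newcommand{\bS}{\mathbf S}\newcommand{\bM}{\mathbf M}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bV}{\mathbf V}\newcommand{\bY}{\mathbf Y}\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}\newcommand{\bA}{\mathbb A}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}\newcommand{\cK}{\mathcal K}\newcommand{\cC}{\mathcal C}
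\newcommand{\cD}{\mathcal D}\newcommand{\fp}{\mathfrak p}\newcommand{\fh}{\mathfrak h}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}\newcommand{\ol}{\overline}
\newcommand{\NN}{\mathrm N}\newcommand{\CC}{\mathrm C}\newcommand{\Ze}{\mathrm Z}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\bl}{bl}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}

\title{The Alperin--McKay conjecture for the prime $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Alperin--McKay conjecture is proved for all $3$-blocks of finite groups. For a group of Lie type over $\mathbb F_q$ and an odd prime dividing $q^2-1$, characters of height zero are compared with those of the normaliser of a $d$-split Levi subgroup by deforming a Hecke algebra. The comparison is uniform in the type and respects automorphisms, Clifford theory and blocks. It yields the inductive Alperin--McKay condition for the quasi-isolated $3$-blocks.
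\end{abstract}
\maketitle

\section{Introduction}

The Alperin--McKay conjecture asserts that an $\ell$-block $B$ of a finite group and its Brauer correspondent $B_D$, in the normaliser of a defect group $D$, contain equally many irreducible characters of height zero. Sp\"ath \cite{Sp13} showed that it holds at $\ell$ once every non-abelian simple group satisfies the \emph{inductive Alperin--McKay} (iAM) condition at $\ell$. By this route Ruhstorfer \cite{Ru25} proved it for $\ell=2$. Its block-free form, the McKay conjecture, was proved for all primes by Cabanes and Sp\"ath \cite{CS24}.

For odd $\ell$ the iAM condition is known for alternating groups and in defining characteristic \cite{Sp13}, for sporadic groups \cite{Bre}, for cyclic defect \cite{KS16} and for maximal defect in type $\mathrm A$ \cite{CS15}. In non-defining characteristic Ruhstorfer \cite{Ru22a} reduced it to quasi-isolated blocks. For $\ell\ge5$ it has since been verified in type $\mathrm A$ \cite{BS20,Ru22b} and, for odd $q$, in types $\mathrm B$ and $\mathrm C$ \cite{CSS21,Br22,BR23}. These verifications rest on computing the Clifford theory of the normaliser of a $d$-split Levi subgroup, as Brough \cite{Br22} does for $\Sp_{2n}(q)$. They leave out the prime $3$, which is bad for the exceptional types, divides centres in types $\mathrm A$ and $\mathrm E_6$, and has defect groups with several maximal abelian normal subgroups. The main result of this paper settles that prime.

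\begin{thm}\label{thmA}
Every finite non-abelian simple group satisfies the iAM condition for the prime $3$. Consequently
\[|\Irr_0(B)|=|\Irr_0(B_D)|\]
for every $3$-block $B$, with defect group $D$, of every finite group.
\end{thm}

The order $d$ of $q$ modulo $3$ is $1$ or $2$, so that the relative Weyl groups act on real hyperplane arrangements. This allows the global and the local Clifford theory to be compared without computing either of them.

\begin{thm}\label{thmB}
Let $\bG$ be connected reductive with a Frobenius endomorphism $F$ defining an $\mathbb F_q$-structure. Let $\ell$ be an odd prime dividing $q^2-1$ and $d$ the order of $q$ modulo $\ell$. Let $\bL$ be a $d$-split Levi subgroup, $Z=\Ze(\bL)^F_\ell$, $N=\NN_{\bG}(\bL)^F$, and let $b$ be a block of $\bL^F$ with defect group $Z$. Assume that
\begin{enumerate}
\item $\CC^\circ_{\bG}(Z)=\bL$,
\item $\bL$ is a torus, or $Z$ lies in the Sylow $\Phi_d$-torus of $\Ze^\circ(\bL)$, and
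\item $b^{\bG^F}$ and $b^N$ have a common defect group.
\end{enumerate}
Then there is a bijection $\Irr_0(b^{\bG^F})\to\Irr_0(b^N)$. If $\bG$ is simple and simply connected and $\bG^F$ is quasi-simple, it can be chosen equivariant for automorphisms and so that corresponding character triples are block isomorphic.
\end{thm}

The precise form, with overgroups, is Theorem~\ref{main}. For $d=1$ the argument builds on Howlett--Lehrer theory \cite{HL80}, which was used for the inductive conditions in \cite{MS16,CSS21}. For $d=2$ the intertwining operators are the morphisms of Deligne--Lusztig varieties of Brou\'e--Michel and Digne--Michel \cite{BM97,DM14}. Digne, Michel and Rouquier \cite{DMR07} showed that they satisfy Hecke relations on the variety of the longest element. Eteve \cite{Et26} has recently proved disjointness of cohomology for varieties of this kind by working in the Hecke category. Theorem~\ref{basis} below is close in spirit to his results, and is proved in full because an explicit basis is needed.

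By \cite{Ku87} and the $k(GV)$ theorem, Theorem~\ref{thmA} also gives Olsson's inequality $|\Irr_0(B)|\le|D:[D,D]|$ for all $3$-blocks.

The proof of Theorem~\ref{thmA} uses the classification of finite simple groups, the McKay theorem, Ruhstorfer's reduction and Breuer's computations for the sporadic groups. It also uses the numerical blockwise Alperin weight conjecture, proved in the preprint \cite{OAI26}. That result is needed only for finitely many blocks, with defect group of order $9$ modulo the centre, arising from $\mathrm F_4(2)$ and ${}^2\mathrm E_6(2)$.

Section~\ref{prelim} collects results on blocks and character triples. Section~\ref{restr} studies Deligne--Lusztig restriction for $d\le2$, and Section~\ref{cliff} proves Theorem~\ref{thmB}. Quasi-isolated $3$-blocks are treated in Section~\ref{qi}. Section~\ref{rest} deals with the remaining groups and completes the proof of Theorem~\ref{thmA}.

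\section{Preliminary results}\label{prelim}

Throughout, $\ell$ is an odd prime, $K=\ol{\mathbb Q}_\ell$, and $\cO$ is the valuation ring of $K$, with maximal ideal $\fp$. Congruences are modulo $\fp$ unless another modulus is given.

\subsection{Character triples}\label{triples}

Let $X\lhd A$ be finite groups and let $A'\le A$ satisfy $A=XA'$ and $\CC_A(X)\le A'$. Put $X'=X\cap A'$. Let $\chi\in\Irr(X)$ be $A$-invariant and $\psi\in\Irr(X')$ be $A'$-invariant. Write $(A,X,\chi)\ge_c(A',X',\psi)$ if there are a finite central extension $\wt A$ of $A$, in which $X$ lifts to a normal subgroup, and extensions $\wt\chi$ of $\chi$ to $\wt A$ and $\wt\psi$ of $\psi$ to the preimage $\wt A'$ of $A'$, lying over the same character of $\CC_{\wt A}(X)$. Write $\ge_b$ if moreover $\CC_A(D)\le A'$ for a defect group $D$ of $\psi$, and the extensions can be chosen with
\begin{equation}\label{bl}
\bl(\wt\psi|_{J\cap\wt A'})^J=\bl(\wt\chi|_J)\qquad\text{for all }X\le J\le\wt A.
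\end{equation}
These are the relations of \cite{NS14}; see Theorem 4.1 there. It suffices to check \eqref{bl} for $J=\langle X,y\rangle$ with $y$ an $\ell'$-element centralising $D$ \cite[Lemmas 2.4, 2.5]{KS15}.

Two central extensions can be pulled back to a common one, and two extensions of $\chi$ differ by a linear character. Hence $\ge_b$ is transitive. It can also be cancelled: if triples on $A$ and on $A'\le A$ are both $\ge_b$ the same triple on $A''\le A'$, all with a common defect group, then the first is $\ge_b$ the second.

Let $B$ be an $A$-stable block of $X$ and $B'$ an $A'$-stable block of $X'$. Call a bijection $\Omega:\Irr_0(B)\to\Irr_0(B')$ \emph{good} if it is $A'$-equivariant and $(A_\chi,X,\chi)\ge_b(A'_\chi,X',\Omega(\chi))$ for all $\chi$. Good bijections are preserved by inflation and by Clifford induction \cite[Lemma 3.12, Theorem 3.14]{NS14}. Three further results are used.
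\begin{itemize}
\item \emph{Going up} \cite[Proposition 4.7(b)]{NS14}. Let $X\le J\lhd A$, and let a block of $J$ cover $B$ and share its defect group $D$. A good bijection from $B$ to $B_D$ gives one from that block to its Brauer correspondent.
\item \emph{Dade--Glauberman--Nagao} \cite[Corollary 5.14]{NS14}. Let $C\le X$ be normal in $A$ with $X/C$ an $\ell$-group. If $D\cap C\le\Ze(X)$, there is a good bijection from $B$ to $B_D$.
\item \emph{McKay} \cite[Theorem B]{CS24}, \cite{Ro23}. For a Sylow $\ell$-subgroup $P$ of $X$ there is an $\NN_A(P)$-equivariant bijection $\Irr_{\ell'}(X)\to\Irr_{\ell'}(\NN_X(P))$ satisfying $\ge_c$.
\end{itemize}

A block $B$ of a quasi-simple group $X$ will be called \emph{AM-good} if there is a good bijection from $B$ to $B_D$ for $A=X\rtimes\Aut(X)_B$, and $\ge_b$ persists modulo $\ker\chi\cap\Ze(X)$. This is a strong iAM-bijection with respect to $\NN_X(D)$ in the sense of \cite{Ru22a}. A simple group satisfies the iAM condition if all blocks of its universal cover are AM-good. Blocks of central defect need no attention. By the butterfly theorem (see \cite[\S1]{Ru22a}), $A$ may be replaced by any finite overgroup inducing the same automorphisms.

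\begin{lm}\label{strong}
If $\Ze(X)_\ell\le[D,D]$, the requirement modulo $\ker\chi\cap\Ze(X)$ is automatic.
\end{lm}
\begin{proof}
As $X$ is perfect, $\ge_c$ passes to the quotient. An $\ell'$-element $y$ centralising $D$ modulo $\Ze(X)_\ell\le\Phi(D)$ centralises $D$. So $\Ze(X)_\ell$ is central in $\langle X,y\rangle$, and \eqref{bl} passes to the quotient for these groups.
\end{proof}

\subsection{Detecting height zero}

Let $Z$ be an abelian $\ell$-subgroup of a finite group $J$, and put $C=\CC_J(Z)$ and $N=\NN_J(Z)$. Let $b$ be a block of $C$ with idempotent $e_b$ and defect group $R$, and put $m=|C:R|_\ell$. For $H\in\{N,J\}$ set
\[\cD(H,b)=\{\chi\in\Irr(H)\mid \chi(e_b)\notin\ell m\ZZ\}.\]

\begin{lm}\label{detect}
\begin{enumerate}
\item $\cD(N,b)=\Irr_0(b^N)$.
\item $\cD(J,b)\subseteq\Irr(b^J)$. If $\cD(J,b)\neq\emptyset$ and $b^J$, $b^N$ have a common defect group, then $\cD(J,b)=\Irr_0(b^J)$.
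\item If two virtual characters of $C$ are congruent modulo $\fp$, their values at $e_b$ are congruent modulo $\ell m$.
\end{enumerate}
\end{lm}
\begin{proof}
Only one block of $N_b$ covers $b$. So its defect group $D$ maps onto a Sylow subgroup of $N_b/C$, and $m=|N_b:D|_\ell$. For $\psi\in\Irr(b^N)$ one has $\psi(e_b)=\psi(1)/|N:N_b|$, and the other characters of $N$ vanish at $e_b$. This gives (1).

Let $E$ be a lattice affording $\chi\notin\Irr(b^J)$. By Nagao's theorem no vertex of a summand of the $N_b$-lattice $e_bE$ contains $Z$. These vertices are therefore conjugate to proper subgroups of $D$, and $\ell m$ divides the rank of $e_bE$. Next, with $z=\Tr_{N_b}^J(e_b)$,
\[\chi(e_b)=\chi(1)\,\omega_\chi(z)/|J:N_b|.\]
As $\omega_\chi(z)$ is constant modulo $\fp$ on $b^J$, (2) follows.

For (3), irreducible Brauer characters are linearly independent modulo $\fp$, and those in $b$ have degree divisible by $m$.
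\end{proof}

\subsection{Two consequences of the McKay theorem}

\begin{lm}\label{descent}
Let $Z\le N$ be normal subgroups of $A$, with $Z$ an $\ell$-group. Let $b$ be a block of $C=\CC_N(Z)$ with defect group $Z$, and suppose that $B=b^N$ is $A$-stable. Then there is a good bijection from $B$ to $B_D$.
\end{lm}
\begin{proof}
By Clifford induction $b$ may be assumed $A$-invariant. Then $CD/C$ is a Sylow subgroup of $N/C$. Let $N_1=\NN_N(CD)$. A height zero character of $B$ is induced from some $\psi\in\Irr(N_\lambda\mid\lambda)$, where $\lambda\in\Irr(b)$ is $D$-invariant and $\ell\nmid\psi(1)/\lambda(1)$. Here $\lambda$ is unique up to $N_1$-conjugacy, and the same description holds for $b^{N_1}$. So, to find a good bijection from $B$ to $b^{N_1}$, one may fix $\lambda$ and replace $N$, $N_1$ and $A$ by its stabilisers.

Replace $(A,C,\lambda)$ by an isomorphic triple $(A^*,C^*,\lambda^*)$ with $C^*$ central and $\lambda^*$ faithful. The McKay theorem for $N^*\lhd A^*$ gives an equivariant bijection $\psi\mapsto\psi_1$ satisfying $\ge_c$. Let $\wt\psi$ and $\wt\psi_1$ be corresponding extensions, and let $y\in\CC_{\wt A}(Z)$. Since $[y,N]\le C$, commutation with $y^*$ is a homomorphism $\nu:N^*/C^*\to C^*$. If $\nu$ is trivial, $y^*$ acts by the same scalar on both sides. Otherwise $\nu$ is non-trivial on the Sylow normaliser $N_1^*/C^*$, by the Frattini argument, and both characters vanish at $y^*$. Thus $\wt\psi$ and $\wt\psi_1$ have proportional restrictions to $\CC_{\wt A}(Z)$. A block of a group $J$ normalising $Z$ is induced from every block of $\CC_J(Z)$ that it covers, so \eqref{bl} holds.

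Finally, the height zero characters of $b^{CD}$ lie over $D$-invariant characters of $Z$, so they are trivial on $[Z,D]$. The same holds for the Brauer correspondent. Modulo $[Z,D]$ the group $Z$ is central in $CD$, and the Dade--Glauberman--Nagao bijection applies. Inflate it and go up from $CD$ to $N_1$.
\end{proof}

\begin{lm}\label{twist}
Let $X$ be quasi-simple, with $[\Out(X),\Out(X)]$ an $\ell$-group. A block $B$ with defect group $D$ is AM-good in each of the following cases.
\begin{enumerate}
\item $D$ is a Sylow subgroup and $\CC_X(D)\le D\Ze(X)$.
\item $\Out(X)$ has cyclic Sylow subgroups, and there is an $\Aut(X)_{B,D}$-equivariant bijection $\Irr_0(B)\to\Irr_0(B_D)$ preserving central characters.
\end{enumerate}
\end{lm}
\begin{proof}
Fix $\chi$, work modulo $\ker\chi\cap\Ze(X)$, and take $\wt A$ with $C=\CC_{\wt A}(X)$ central. In case (1) blocks of maximal defect are determined by central characters, so the McKay bijection maps $\Irr_0(B)$ onto $\Irr_0(B_D)$ and satisfies $\ge_c$. In case (2), $\ge_c$ holds because invariant characters extend over quotients with cyclic Sylow subgroups.

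Now argue as in \cite[Lemma 3.2]{CS15}. Let $I/XC$ be a Hall $\ell'$-subgroup of $\wt A/XC$. It embeds into the abelianisation of $\wt A/XC$. The block of $I$ induced from that of $\wt\psi$ covers $\bl(\wt\chi|_{XC})$, so it contains $\wt\chi|_I\,\nu$ for a linear character $\nu$ of $I/XC$. Extend $\nu$ to $\wt A$ and replace $\wt\chi$ by $\wt\chi\nu$. Then \eqref{bl} holds for $I$. Every $\ell'$-element is conjugate into $I$, so \eqref{bl} holds for all $J$ by \cite[Lemmas 2.4, 2.5]{KS15}.
\end{proof}

\section{Restriction to $d$-split Levi subgroups}\label{restr}

\subsection{Setup}

Let $\bG$ be connected reductive with a Frobenius endomorphism $F$ defining an $\mathbb F_q$-structure, where $\ell\nmid q$. Let $d\in\{1,2\}$. Groups of $F$-fixed points are denoted by the corresponding plain letters.

Fix a group $\bA$ with $G\lhd\bA$, acting on $\bG$ compatibly with conjugation. Its elements are to commute with $F$ and to act as bijective morphisms of algebraic groups or inverses of such. Assume that $\bA$ has a central element $f$, acting as $F^2$, such that $A=\bA/\langle f\rangle$ is finite. The transfer gives a homomorphism $\deg:\bA\to\mathbb Q$ with $\deg f=1$. Finite subgroups of $\bA$ are identified with their images in $A$.

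Let $\bL$ be a $d$-split Levi subgroup, $\bS$ the Sylow $\Phi_d$-torus of $\Ze^\circ(\bL)$, and $N=\NN_G(\bL)$. The roots outside $\bL$ define a hyperplane arrangement in $Y(\bS)\otimes\mathbb R$. Its chambers correspond to the parabolic subgroups $\bP=\bL\bU$ with $F(\bP)=\bP$ if $d=1$, and $F(\bP)=\bP^-$ if $d=2$. Call this set $\cP(\bL)$. Say that $\bP'$ lies \emph{between} $\bP$ and $\bP''$ if $\bU\cap\bU''\le\bU'$.

Let $E$ be a $KG$-module. For $d=1$ put $r_{\bP}(E)=E^U$, and let $\tau_{\bP'|\bP}:r_{\bP}(E)\to r_{\bP'}(E)$ be averaging over $U'$. This is an isomorphism \cite{HL94}.

For $d=2$ let $\bY_{\bP}=\{g\in\bG\mid g^{-1}F(g)\in\bU^-\}$. It is the Deligne--Lusztig variety of $\bP$, and a $G$-torsor over $\bU^-$. Put
\[r_{\bP}(E)=(H^*_c(\bY_{\bP},K)\otimes E)^G=H_c^*(\bU^-,\mathcal E),\]
where $\mathcal E$ is the local system attached to $E$. For $g\in\bY_{\bP}$ write $g^{-1}F(g)=v_1v_2$ with $v_1\in\bU^-\cap\bU'$ and $v_2\in\bU^-\cap\bU'^-$, and set $D_{\bP'|\bP}(g)=gv_1$. Its Lang image is $v_2F(v_1)\in\bU'^-$, so $D_{\bP'|\bP}$ is a $G\times L$-equivariant morphism $\bY_{\bP}\to\bY_{\bP'}$. Splitting $\bU^-$ into three factors gives $D_{\bP''|\bP'}D_{\bP'|\bP}=D_{\bP''|\bP}$ when $\bP'$ lies between $\bP$ and $\bP''$. Since $D_{\bP^-|\bP}=F$, all these maps are universal homeomorphisms. Let $\tau_{\bP'|\bP}$ be the resulting transport of structure on cohomology.

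In both cases $r_{\bP}(E)$ is a graded $KL$-module whose Euler characteristic is the Lusztig restriction ${}^*R^{\bG}_{\bL\subset\bP}(E)$, and
\begin{equation}\label{between}
\tau_{\bP''|\bP'}\tau_{\bP'|\bP}=\tau_{\bP''|\bP}\qquad\text{if $\bP'$ lies between $\bP$ and $\bP''$.}
\end{equation}
If $E$ is a $KJ$-module with $G\le J\le A$, any $y\in\NN_{\bA}(\bL)$ with image in $J$ maps $r_{\bP}(E)$ to $r_{y\bP}(E)$, compatibly with the maps $\tau$. Put $\theta_y=\tau_{\bP|y\bP}\,y$.

Let $\bM\ge\bL$ be $d$-split and let $\bQ\in\cP(\bM)$ contain $\bP$. Then $r_{\bP}=r^{\bM}_{\bP\cap\bM}r_{\bQ}$; for $d=2$, multiplication identifies $\bY_{\bQ}\times_M\bY^{\bM}_{\bP\cap\bM}$ with $\bY_{\bP}$. If also $\bP'\le\bQ$, then $\tau_{\bP'|\bP}$ corresponds to the analogous map for $\bM$.

Call an irreducible $KG$-module $E$ \emph{cuspidal} if $r_{\bP}(E)=0$ for all proper $d$-split $\bL$ and all $\bP\in\cP(\bL)$.

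\subsection{A basis of intertwining operators}

Let $e\in KL$ be the sum of the central idempotents of the cuspidal characters of $L$.

\begin{thm}\label{basis}
\begin{enumerate}
\item Let $\bL'$ be $d$-split and $\bP'\in\cP(\bL')$. If $E$ is irreducible, $e\,r_{\bP}(E)\ne0$ and $r_{\bP'}(E)\ne0$, then $\bL$ is $G$-conjugate to a subgroup of $\bL'$.
\item The map $n\mapsto\theta_n$ induces a linear isomorphism
\[KNe\longrightarrow\prod_{E\in\Irr(G)}\Hom_K(e\,r_{\bP}(E),r_{\bP}(E)).\]
\end{enumerate}
\end{thm}

\begin{proof}
For $d=1$ this is Harish-Chandra theory \cite{HL80}. Let $d=2$. The pairs $\bT\le\bB=\bT\bV$ with $F(\bB)=\bB^-$ form one $G$-class, and $F$ induces an automorphism $\sigma$ of the corresponding Coxeter system $W$. After conjugation, $\bP$ and $\bP'$ are the standard parabolic subgroups for $\sigma$-stable sets $I$ and $I'$ of simple reflections. Conversely, every $\sigma$-stable set gives a $2$-split Levi subgroup.

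\emph{Step 1: reformulation.} By Poincar\'e duality,
\[\mathcal H:=(H_c^*(\bY_{\bP})\otimes H^*(\bY_{\bP'}))^G=\bigoplus_E r_{\bP}(E)\otimes r_{\bP'}(E)^\vee .\]
Let $L$ act through the first factor. Let $\mathcal J$ be the derived direct image of the constant sheaf under $\bY_{\bP'}\to\bG/\bP'$. Then $\mathcal H=H^*_c(\bY_{\bP}\times\bG/\bP',\mathcal J)^G$. The map $(g,h\bP')\mapsto(g^{-1}F(g),g^{-1}h\bP')$ identifies the quotient by $G$ with $\bU^-\times\bG/\bP'$. Stratify this variety by the $\bP$-orbits on the second factor.

For $x\in W_{I'}$ let $\nabla_x$ be the derived direct image on $\bG$ of the local system on $\bB x\bB^-$ given by the Lang covering of $\bT$ for $xF$. It is equivariant for
\[\mathfrak B=\{(b,b')\in\bB\times\bB^-\mid b'_{\bT}=F(b_{\bT})\}.\]
Its pull-back along $h\bB\mapsto h^{-1}F(h)$ is the direct image on $\bG/\bB$ of the constant sheaf on
\[\bY(x)=\{h\bV\mid h^{-1}F(h)\in\bV\dot x\bV^-\}=\bY_{\bP'}\times_{L'}\bY^{\bL'}(x).\]
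Every irreducible representation of $L'$ occurs in some $H^*(\bY^{\bL'}(x))$. So $\mathcal J$ is a summand of a sum of shifts of the direct images of these complexes on $\bG/\bP'$. To prove vanishing on a subvariety of $\bU^-\times\bG/\bP'$, it therefore suffices to prove it on the preimage in $\bU^-\times\bG/\bB$, with coefficients $\nabla_x(h^{-1}vF(h))$ at $(v,h\bB)$, for all $x$.

\emph{Step 2: averaging.} For $\Sigma\subseteq W$ let $\cC(\Sigma)$ be the triangulated category generated by the derived direct images on $\bG$ of Kummer local systems on the cells $\bB z\bB^-$, $z\in\Sigma$. Note that $\bB z\bB^-$ has codimension $l(z)$. Put
\begin{align*}
(w*\cK)(g)&=R\Gamma_c\bigl(u\in\bV\cap{}^w\bV^-,\ \cK(\dot w^{-1}ug)\bigr),\\
(\cK*w^{-1})(g)&=R\Gamma_c\bigl(v\in\bV^-\cap{}^w\bV,\ \cK(gv\dot w)\bigr).
\end{align*}
These operations compose along reduced expressions. Let $s$ be simple and $\cK$ a generator of $\cC(z)$. Then $s*\cK$ is the direct image of a twisted external product under the proper map $\bP_s\times^{\bB}\bG\to\bG$. Hence it is the derived direct image of its restriction to $\bB z\bB^-\cup\bB sz\bB^-$, and it lies in $\cC(z,sz)$. If $sz>z$, its stalk at $\dot z$, in the open one of these two cells, is $R\Gamma_c(\mathbf A^1,Rj_*\mathcal L)$ for a Kummer system $\mathcal L$ on $\mathbf G_m$. This vanishes, so $s*\cK\in\cC(sz)$. The same holds on the right. These are the rules for multiplying Bruhat cells, so
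\begin{equation}\label{cells}
w*\nabla_x*y^{-1}\in\cC\bigl(\{z\mid\bB z\bB\subseteq\bB w\bB x\bB y^{-1}\bB\}\bigr).
\end{equation}

\emph{Step 3: a general orbit.} Consider $\bP w\bB/\bB$ with $w$ minimal in $W_Iw$. Write $w=w_1w_2$, with $w_1$ minimal in $W_IwW_{I'}$ and $w_2\in W_{I'}$. Put $\bB_L=\bB\cap\bL$. The map $(u,l\bB_L)\mapsto ul\dot w\bB$ from $\bU\times\bL/\bB_L$ to the orbit is an affine space bundle. Substitute $vF(u)$ for $v$ and integrate over $u$ and $v$. Up to a shift, the contribution of the orbit becomes
\[R\Gamma\bigl(\bL/\bB_L,\ \mathcal I(l^{-1}F(l))\bigr),\qquad
\mathcal I(m)=R\Gamma_c\bigl(\bU\times\bU^-,\ \nabla_x(\dot w^{-1}umvF(\dot w))\bigr).\]
The complex $\mathcal I$ is equivariant for the analogue of $\mathfrak B$ in $\bL$. Up to a shift it is the restriction of $w*\nabla_x*\sigma(w)^{-1}$ to $\bL$.

The open set $\bP\bP^-=\bU\times\bL\times\bU^-$ misses the closure of $\bB z\bB^-$ unless $z\in W_I$. Suppose that $z\in W_I$ occurs in \eqref{cells} for $y=\sigma(w)$. Then $\bB w^{-1}\bB z\bB=\bB w^{-1}z\bB$ meets $\bP'\sigma(w)^{-1}\bB$. Hence $z\in w_1W_{I'}\sigma(w_1)^{-1}$. This forces $\sigma(w_1)=w_1$ and $z\in W_{I_1}$, where $I_1=I\cap w_1I'w_1^{-1}$ is $\sigma$-stable.

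So $\mathcal I$ has non-zero costalks only on the cells of $\bL$ indexed by $W_{I_1}$, and it vanishes if $\sigma(w_1)\neq w_1$. Filtering by costalks, every constituent of the contribution occurs in some $H^*(\bY^{\bL}(z))$ with $z\in W_{I_1}$. By transitivity it then occurs in $H^*(\bY^{\bL}_{\bQ})$, where $\bQ$ is the standard parabolic subgroup of $\bL$ for $I_1$. It is therefore not cuspidal if $I_1\ne I$. Thus $e$ annihilates the contribution unless $\sigma(w_1)=w_1$ and $I\subseteq w_1I'w_1^{-1}$. This proves (1).

\emph{Step 4: the normalising orbits.} Let $\bP'=\bP$. The remaining orbits are $\bP n\bP/\bP$ for $nL\in N/L$, where $n$ represents a $\sigma$-fixed $w$ normalising $I$. As $l(xw^{-1})=l(x)+l(w)$, the complex $\nabla_x*w^{-1}$ is supported on the closure of $\bP w^{-1}\bP^-$. For fixed $h=ul\dot w$, the integral over $v\in\bU^-$ is a shift of its stalk at $\dot w^{-1}\cdot l^{-1}u^{-1}l\cdot l^{-1}F(l)$. In $\bP\backslash\bG$, the closure of the $\bP^-$-orbit of $\bP\dot w^{-1}$ meets the $\bP$-orbit of that point only in the point itself. So the integral vanishes unless $h\bP=n\bP$.

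\emph{Step 5: conclusion.} By Steps 3 and 4, restriction to the closed subvariety $\{(g,gn\bP)\mid n\in N\}$ of $\bY_{\bP}\times\bG/\bP$ is an isomorphism on $e\mathcal H$. The preimage of this subvariety in $\bY_{\bP}\times\bY_{\bP}$ is the disjoint union, over $n\in N$, of the graphs of $\varphi_n(g)=D_{n\bP|\bP}(g)n$. Also $H^*_c(\bY_{\bP})^G=H^*_c(\bU^-)$ is one-dimensional. Hence
\[a\otimes a'\longmapsto\Bigl(\int a\cup\varphi_n^*a'\Bigr)_{n\in N}\]
maps $e\mathcal H$ isomorphically onto $eK^N$. Up to non-zero scalars depending only on $nL$, and inversion in $N$, this is the transpose of the map in (2).
\end{proof}

\begin{cor}\label{cusp}
Let $E$ be irreducible. If $e\,r_{\bP}(E)\neq0$, then $r_{\bP}(E)$ lies in a single degree and its constituents form one $N$-orbit. Moreover $E$ is cuspidal if ${}^*R^{\bG}_{\bL\subset\bP}(E)=0$ for all proper $d$-split $\bL$ and all $\bP\in\cP(\bL)$.
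\end{cor}
\begin{proof}
The $\theta_n$ preserve degrees and permute the isotypic components as $N$ does, so the first claim follows from Theorem~\ref{basis}(2). For the second take $\bL$ minimal with $r_{\bP}(E)\neq0$. By transitivity all constituents of $r_{\bP}(E)$ are cuspidal, so there is no cancellation.
\end{proof}

\subsection{A congruence}

\begin{lm}\label{smith}
Let $Z\le\Ze(\bL)^F$ be an $\ell$-group with $\CC^\circ_{\bG}(Z)=\bL$. Let $E$ be a $KJ$-module with character $\chi$, where $G\le J\le A$. Let $y\in\NN_{\bA}(\bL)$ have image in $J$, and let $\tau$ be any composite of maps $\tau_{\cdot|\cdot}$ leading from $y\bP$ to $\bP$. Then
\[\sum_i(-1)^i\Tr(\tau y\mid r^i_{\bP}(E))\pmod{\fp}\]
depends only on the Brauer character of $E$. If $y$ centralises $Z$, it equals $\chi(y)$ modulo $\fp$.
\end{lm}
\begin{proof}
For $d=1$ the trace is an average of values $\chi(yu_1\cdots u_k)$ over a product of groups $U_i$, of order prime to $\ell$. If $y$ centralises $Z$, conjugation by $Z$ permutes the terms and fixes only the one with all $u_i=1$. This gives both claims.

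For $d=2$ choose a lattice in $E$ and reduce modulo $\fp$. The trace becomes that on $R\Gamma_c(\bU^-,\ol{\mathcal E})$, which is additive in the reduction of $E$. Suppose that $y$ centralises $Z$. Then $\tau y$ commutes with the conjugation action of $Z$ on $\bU^-$. It fixes the point $1$ and acts on the stalk there as $y$. The complement of $1$ is the union of the $\tau y$-stable strata on which the stabiliser is a given $Z'<Z$. On such a stratum, filter $\ol{\mathcal E}$ by powers of the augmentation ideal of $Z'$. The group $Z/Z'$ acts freely, so the cohomology of each subquotient is a perfect complex over its group algebra. The trace of an endomorphism of such a complex is a multiple of $|Z/Z'|$, hence zero.
\end{proof}

\section{The Clifford theory of the normaliser}\label{cliff}

\subsection{Setup}

Keep the notation of Section~\ref{restr}.

\begin{hyp}\label{H}
The order of $q$ modulo $\ell$ is $d$. The group $Z=\Ze(\bL)^F_\ell$ satisfies $\CC^\circ_{\bG}(Z)=\bL$. Either $\bL$ is a torus or $Z\le\bS$. Finally, $b_0$ is a block of $L$ with defect group $Z$.
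\end{hyp}

This is assumed throughout the section. The group $N/L$ acts faithfully on $Y(\bS)$, hence on $Y(\bS)/\ell$ by Minkowski's lemma, hence on $Z$. So $\CC_G(Z)=L$. Put $\wh N=\NN_A(\bL)=\NN_A(Z)$.

The characters of $b_0$ are $\lambda_\omega$ for $\omega\in\Irr(Z)$. Here $\lambda_\omega(g)=\omega(g_\ell)\lambda_1(g_{\ell'})$ if $g_\ell\in Z$, and $\lambda_\omega(g)=0$ otherwise. They all reduce to the same irreducible Brauer character.

\begin{lm}
All characters of $b_0$ are cuspidal.
\end{lm}
\begin{proof}
One may assume that $Z\le\bS$. Suppose that $\lambda_1$ is not cuspidal, and take $\bM<\bL$ minimal with $r_{\bQ}(\lambda_1)\ne0$. Let $Z'$ be the $\ell$-part of the group of fixed points of the Sylow $\Phi_d$-torus of $\Ze^\circ(\bM)$. It properly contains $Z$. By Corollary~\ref{cusp}, the character of $r_{\bQ}(\lambda_1)$ is $\pm{}^*R^{\bL}_{\bM}\lambda_1$. By the character formula it vanishes on $Z'\setminus Z$. So its restriction to $Z'$ is a multiple of the regular character of $Z'/Z$, and has both trivial and non-trivial constituents. This is impossible, as the constituents of $r_{\bQ}(\lambda_1)$ are conjugate.

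The character formula now gives ${}^*R^{\bL}_{\bM}\lambda_\omega=0$ for all $\omega$ and all proper $\bM$. Apply Corollary~\ref{cusp}.
\end{proof}

Fix $\lambda\in\Irr(b_0)$ and put $\cF_{\bP}(E)=\Hom_L(\lambda,r_{\bP}(E))$. Let $W_\lambda=N_\lambda/L$ and $\wh W=\wh N_\lambda/L$. Choose a projective representation $\Pi$ of $\wh N_\lambda$ associated with $\lambda$, with factor set of finite order. For a $K\wh N$-module $E'$, the formula $\phi\mapsto y\phi\,\Pi(y)^{-1}$ makes $\Hom_L(\lambda,E')$ a module for a twisted group algebra $\cA^0$ of $\wh W$. Let $\Gamma\subset\cA^0$ be the group of multiples of the basis elements by roots of unity. By the same formula, an element $n\in\Gamma$ over $W_\lambda$ maps $\cF_{\bP}(E)$ to $\cF_{n\bP}(E)$.

\subsection{Relative rank one}

\begin{lm}\label{rankone}
For each hyperplane $\fh$ there are $a_\fh\in1+\fp$ and $\beta_\fh\in\cA^0$ such that
\[\tau_{\bP|\bP'}\tau_{\bP'|\bP}=a_\fh+\beta_\fh\tau_{\bP'|\bP}\quad\text{on }\cF_{\bP}(E)\]
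whenever $\bP$ and $\bP'$ are adjacent along $\fh$. Either $\beta_\fh=0$, or $\beta_\fh=b_\fh s_\fh$ with $b_\fh\in\fp$ and $s_\fh\in\Gamma$ an involution lying over a reflection of $W_\lambda$ in $\fh$. Moreover $a_{y\fh}=a_\fh$ and $\beta_{y\fh}=y\beta_\fh y^{-1}$ for $y\in\Gamma$.
\end{lm}
\begin{proof}
By transitivity, $\bG$ may be replaced by the centraliser of the subtorus of $\bS$ defined by $\fh$. Then $|N/L|\le2$. The left-hand side commutes with all $\theta_n$. By Theorem~\ref{basis} it is therefore a scalar $c$ on $r_{\bP}(E)$, for each irreducible $E$ with $\cF_{\bP}(E)\neq0$. The character $\rho$ of $r_{\bP}(E)$ is $\lambda$ or the sum of two conjugates of $\lambda$. As $\ell$ is odd and $\lambda$ is irreducible modulo $\fp$, one has $\rho\not\equiv0$. Lemma~\ref{smith}, applied with and without $\tau_{\bP|\bP'}\tau_{\bP'|\bP}$, gives $c\rho\equiv\rho$. So $c\equiv1$. If $W_\lambda=1$ there is only one such $E$, and the formula holds with $\beta_\fh=0$.

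Otherwise let $s\in\Gamma$ be an involution over the generator of $W_\lambda$, and let $\wt\lambda$ be the corresponding extension of $\lambda$ to $N$. Put $T=s\tau_{\bP'|\bP}$, so that $T^2=\tau_{\bP|\bP'}\tau_{\bP'|\bP}$. By Theorem~\ref{basis} there are exactly two modules $E$. Each has $\dim\cF_{\bP}(E)=1$, and $T$ acts on these spaces by scalars $x_1\neq x_2$ with $x_i^2\equiv1$.

Since $s$ acts non-trivially on $Z$, some $\lambda'\in\Irr(b_0)$ is not $s$-invariant. The virtual characters $R^{\bG}_{\bL}\lambda$ and $R^{\bG}_{\bL}\lambda'$ have the same reduction modulo $\fp$. For $y\in N\setminus L$, the alternating trace of $\theta_y$ is $(x_1+x_2)\wt\lambda(y)$ on the first. On the second it is $0$, because $\theta_y$ swaps two isotypic components. As $\lambda$ is irreducible modulo $\fp$, some $\wt\lambda(y)$ is a unit. So $x_1+x_2\equiv0$ by Lemma~\ref{smith}. Take $a_\fh=-x_1x_2$ and $\beta_\fh=(x_1+x_2)s$.

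The operators $1$ and $T$ are linearly independent, so $a_\fh$ and $\beta_\fh$ are unique. This gives the equivariance.
\end{proof}

\subsection{Deforming the Hecke algebra}

Divide $\tau_{\bP'|\bP}$, on $\cF_{\bP}$, by the product of the roots $a_\fh^{1/2}\in1+\fp$ over the hyperplanes separating $\bP$ from $\bP'$. Then \eqref{between} persists, and Lemma~\ref{rankone} holds with $a_\fh=1$. Call $\fh$ \emph{essential} if $\beta_\fh\ne0$. Crossing one wall at a time gives the following two facts.
\begin{itemize}
\item[(G1)] $\tau_{\bP''|\bP'}\tau_{\bP'|\bP}=\tau_{\bP''|\bP}$ if no essential hyperplane separates $\bP'$ from both $\bP$ and $\bP''$.
\item[(G2)] Any composite of maps $\tau^{\pm1}$ leading from $\bP'$ to $\bP$ differs from $\tau_{\bP|\bP'}$ by a $\fp$-linear combination of maps $\tau_{\bP|n\bP'}\,n$, with $n\in\Gamma$ over $W_\lambda$.
\end{itemize}

For $d=1$ the whole of $\Gamma$ acts on $\bigoplus_{\bP}\cF_{\bP}(E)$ when $E$ is a $KA$-module. For $d=2$ a correction is needed, because $f$ acts as $F^2=D_{\bP|\bP^-}D_{\bP^-|\bP}$. Let $E$ be an irreducible $KG$-module with $\cF_{\bP}(E)\neq0$. As $f$ commutes with all $\theta_n$, it acts on $r_{\bP}(E)$ by a scalar $\xi$. This scalar lies in $1+\fp$ by (G2), and is constant on $\bA$-orbits. For each value $\xi$ choose a homomorphism from the cyclic group $\deg\bA$ to $1+\fp$ sending $1$ to $\xi^{-1}$. On the corresponding isotypic components, multiply the action of $y$ by its value at $\deg y$. Now $f$ acts trivially and $\Gamma$ acts. All the rescalings are by elements of $1+\fp$, so Lemma~\ref{smith} remains valid.

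Choose the signs of the $s_\fh$, for $\fh$ essential, so that $b_\fh$ is constant on orbits. Then $ys_\fh y^{-1}=s_{y\fh}$ for all $y\in\Gamma$. A finite real reflection group is presented by its reflections together with their conjugation relations. So the $s_\fh$ generate a normal subgroup $R$ of $\Gamma$, which maps isomorphically onto the reflection group of the essential hyperplanes. Thus $\Gamma=R\rtimes\Gamma_0$, where $\Gamma_0$ stabilises the $R$-chamber containing $\bP$.

Put $T_y=\tau_{\bP|y\bP}\,y$ for $y\in\Gamma$. Let $l(y)$ be the number of essential hyperplanes separating $\bP$ from $y\bP$. By (G1) and Lemma~\ref{rankone},
\begin{equation}\label{hecke}
T_yT_{y'}=T_{yy'}\ \text{ if }l(yy')=l(y)+l(y'),\qquad T_s^2=1+b_\fh T_s\ \text{ for $s=s_\fh$ simple.}
\end{equation}
For the second relation, conjugate by a map $\tau$ to a chamber that lies in the same $R$-chamber as $\bP$ and has $\fh$ as a wall.

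Choose $0\neq\pi\in\fp$ dividing all $b_\fh$. Let $\cA(t)$ be the $\cO[t]$-algebra defined by \eqref{hecke}, with $b_\fh$ replaced by $tb_\fh/\pi$ and with roots of unity identified with scalars. It is a crossed product of an Iwahori--Hecke algebra of $R$, so it is free, with basis indexed by $\wh W$. For $G\le J\le A$ put $N_J=\wh N\cap J$, and let $\cA_J(t)$ be the subalgebra indexed by $(N_J)_\lambda/L$. Let $\mathcal E_J$ be the set of $\chi\in\Irr(J)$ with $\cF_{\bP}(\chi)\neq0$.

\begin{prop}\label{sigma}
There are bijections $\sigma_J:\mathcal E_J\to\Irr(N_J\mid\lambda)$ with the following properties.
\begin{enumerate}
\item They commute with conjugation by $\wh N_\lambda$ and preserve multiplicities in restrictions.
\item For $\chi\in\mathcal E_J$ there is a sign $\varepsilon$ such that $\chi(y)\equiv\varepsilon\,\sigma_J(\chi)(y)$ for all $y\in\CC_J(Z)$.
\item If $c\in\Ze(J)$ has a preimage in $\bA$ acting trivially on $\bG$, then $c$ acts by the same scalar in $\chi$ and $\sigma_J(\chi)$.
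\end{enumerate}
If $\bA$ is pulled back along a central extension of a subgroup of $A$, the same choices may be used, and $\sigma_J$ is unchanged for each finite subgroup $J\geq G$ of $\bA$ that lifts.
\end{prop}
\begin{proof}
By Clifford theory, $\Irr(N_J\mid\lambda)$ is in bijection with the simple modules of the twisted group algebra $K\cA_J(0)$.

Next, $K\cA_J(\pi)\to\prod_{\chi\in\mathcal E_J}\End_K(\cF_{\bP}(\chi))$ is an isomorphism. For $J=G$ this is Theorem~\ref{basis}(2). In general let the $KG$-module $M$ represent $\cF_{\bP}$. The target is the endomorphism algebra of the module induced from $M$ to $J$, that is $\bigoplus_{jG}\Hom_G(M,{}^jM)$. By Theorem~\ref{basis} and Corollary~\ref{cusp}, the summand for $jG$ is zero unless $jG$ contains some $y\in\wh N_\lambda$. In that case it is $T_yK\cA_G(\pi)$, as required.

Let $\mathcal R$ be the integral closure of $\cO[t]$ in an algebraic closure of $K(t)$, and let $\mathfrak m$ be a maximal ideal over $(\fp,t)$. By going down, $\mathfrak m$ contains primes over $(t)$ and over $(t-\pi)$. They give homomorphisms $\iota_0,\iota_\pi:\mathcal R\to\cO$ which agree modulo $\fp$. Both specialised algebras are semisimple. By Tits' deformation theorem \cite[\S68]{CR87}, the irreducible characters of the generic algebra take values in $\mathcal R$ on the $T_y$ and specialise bijectively under both $\iota_0$ and $\iota_\pi$. This defines $\sigma_J$ and proves (1). It also shows that, for $\psi=\sigma_J(\chi)$,
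\begin{equation}\label{trace}
\Tr(T_y\mid\cF_{\bP}(\chi))\equiv\Tr(y\mid\Hom_L(\lambda,\psi)).
\end{equation}

For (2), Theorem~\ref{basis} and Corollary~\ref{cusp} show that $r_{\bP}(\chi)$ lies in one degree $i$, and that its constituents are the $N_J$-conjugates of $\lambda$. By Lemma~\ref{smith}, $\chi(y)\equiv(-1)^i\Tr(\theta_y\mid r_{\bP}(\chi))$. Only the conjugates ${}^n\lambda$ fixed by $y$ contribute to this trace or to $\psi(y)$. Put $y'=n^{-1}yn$. Conjugating by $n$ and by a map $\tau$, the contribution of ${}^n\lambda$ becomes $\Tr\Pi(y')\cdot\Tr(T'\mid\cF_{\bP}(\chi))$, where $T'\in T_{y'}+\fp\cA_J(\pi)$ by (G2). By \eqref{trace} this is congruent to the contribution of ${}^n\lambda$ to $\psi(y)$.

In (3), the preimage of $c$ has degree $0$ and acts on $r_{\bP}(E)$ through its action on $E$. The element $T_c$ is central of finite order in $\cA_J(t)$. So its eigenvalue on a simple module is the same under both specialisations. The last assertion is clear from the construction.
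\end{proof}

\subsection{The proof of Theorem~\ref{thmB}}

Let $X\geq G$ be a finite normal subgroup of $\bA$. Let $b$ be a block of $\CC_X(Z)$ covering $b_0$, and put $B'=b^{N_X}$ and $B=b^X$. Choose one $\lambda$ from each $\wh N$-orbit meeting $\Irr(b_0)$, and transport $\sigma_X$ along these orbits. By Corollary~\ref{cusp} this gives an $\wh N$-equivariant bijection $\sigma$. Its domain consists of the $\chi\in\Irr(X)$ for which $r_{\bP}(\chi)$ contains a character from one of these orbits. Its image consists of the characters of $N_X$ lying over one.

If $\chi$ is in the domain, then $\chi\in\cD(X,b)$ if and only if $\sigma(\chi)\in\cD(N_X,b)$, by Proposition~\ref{sigma}(2) and Lemma~\ref{detect}(3). Suppose that it is not, and let $e_0$ be the sum of the $\wh N$-conjugates of $e_{b_0}$. Lemma~\ref{smith} gives $\chi(ye_0)\equiv0$ for all $y\in\CC_X(Z)$, so $\chi\notin\cD(X,b)$. By Lemma~\ref{detect} therefore
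\begin{equation}\label{inB}
\sigma^{-1}(\Irr_0(B'))=\cD(X,b)\subseteq\Irr(B).
\end{equation}

\begin{thm}\label{main}
Assume Hypothesis~\ref{H}. Suppose that $B$ is $A$-stable and has a defect group $D$ in common with $B'$. Then $\sigma$ restricts to a bijection $\Irr_0(B)\to\Irr_0(B')$, and $A=X\wh N_{B'}$.

Suppose also that every element of $\bA$ centralising $X$ acts on $\bG$ as a power of $F$. Then this bijection is good. If moreover $b$ has defect group $Z$, there is a good bijection from $B$ to the Brauer correspondent of $B'$ in $\NN_X(D)\cap\NN_X(Z)$.
\end{thm}
\begin{proof}
The first claim follows from \eqref{inB} and Lemma~\ref{detect}(2). Let $a\in A$ and $\chi\in\Irr_0(B)$. Both $r_{\bP}(\chi)$ and $r_{a\bP}(\chi)$ have cuspidal constituents, so $\bL$ and ${}^a\bL$ are $X$-conjugate by Theorem~\ref{basis}(1). Thus $A=X\wh N$. As $\sigma$ is equivariant, $\wh N$ stabilises $B'$.

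Let $\psi=\sigma(\chi)$ lie over $\lambda$. Choose a central extension $\wt A$ of $A_\chi$ to which $\chi$ has an extension $\wt\chi$, and put $\wt\psi=\sigma_{\wt A}(\wt\chi)$. By Proposition~\ref{sigma}(1), $\wt\psi$ extends $\psi$, and $\sigma_J(\wt\chi|_J)=\wt\psi|_{N_J}$ for all $X\le J\le\wt A$.

Let $c\in\CC_{\wt A}(X)$. Then $c^2$ has a preimage acting trivially on $\bG$. By Proposition~\ref{sigma}(3) for $J=\langle X,c\rangle$, the scalars of $c$ in $\wt\chi$ and $\wt\psi$ agree up to sign. They agree modulo $\fp$ by Proposition~\ref{sigma}(2), because $\psi\not\equiv0$ on $\CC_X(Z)$. Hence they are equal.

Finally let $X\le J\le\wt A$. The character $\wt\psi|_{N_J}$ extends a character of height zero, so it has height zero. By Lemma~\ref{detect}(1) it lies in $\cD(N_J,\wt b)$ for a block $\wt b$ of $\CC_J(Z)$. By Proposition~\ref{sigma}(2) and Lemma~\ref{detect}(3), $\wt\chi|_J\in\cD(J,\wt b)$. So $\wt\chi|_J$ lies in $\wt b^J$, which is \eqref{bl}. The last claim follows from Lemma~\ref{descent}.
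\end{proof}

Suppose now that $\bG$ is simple and simply connected and that $G$ is quasi-simple. Take for $\bA$ the stabiliser of $B$ in the semidirect product of $G$ with the group generated by $\bG_{\rm ad}^F$ and the field and graph endomorphisms commuting with $F$, and take $f=F^2$. This group induces all of $\Aut(G)_B$, and its elements centralising $G$ act as powers of $F$. So Theorem~\ref{thmB} is the case $X=G$.

\section{Quasi-isolated $3$-blocks}\label{qi}

Let $\ell=3$, and let $\bG$ be simple and simply connected with $G$ quasi-simple. Let $B$ be a block of non-central defect in the series $\mathcal E_3(G,s)$ of a semisimple $3'$-element $s$ of the dual group. Assume that $s$ is \emph{strictly quasi-isolated}, that is, $\CC^\circ(s)\CC(s)^F$ lies in no proper $F$-stable Levi subgroup of $\bG^*$. Put $3^a=(q^2-1)_3$.

By \cite{Bo05}, outside type $\mathrm A$ the order $o$ of $s$ is $1$, $2$, $4$ or $5$. For $G=\SL_n(\epsilon q)$, the eigenvalues of $s$ are, up to a scalar, the $o$-th roots of unity, each with multiplicity $m=n/o$. The component group of $\CC(s)$ permutes the eigenspaces regularly. Strictness forces $F$ to act trivially on this group, so $o\mid q-\epsilon$.

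\subsection{The Levi subgroup}

By \cite[Theorem A]{KM15} there are a $d$-split Levi subgroup $\bL$ and $\lambda\in\mathcal E(L,s)$ with the following properties, where $\bC=\CC^\circ_{\bL^*}(s)$.
\begin{itemize}
\item All constituents of $R^{\bG}_{\bL}\lambda$ lie in $B$.
\item The tori $\Ze^\circ(\bC)$ and $\Ze^\circ(\bL^*)$ have the same Sylow $\Phi_d$-torus.
\item The Jordan correspondent of $\lambda$ lies over a $d$-cuspidal unipotent character $\lambda_s$ of $C$ whose restriction to $[\bC,\bC]^F$ has central defect.
\end{itemize}

\begin{lm}\label{levi}
Hypothesis~\ref{H} holds for $\bL$ and $b=\bl(\lambda)$, and $b^G=B$.
\end{lm}
\begin{proof}
Suppose that $G={}^3\mathrm D_4(q)$. Then $\bC$ is a torus or has only factors of type $\mathrm A_1$, since otherwise $B$ has defect zero. Such factors have no $d$-cuspidal unipotent characters. So $\bL$ is a torus, the centraliser of a Sylow $\Phi_d$-torus, and $b$ has defect group $Z$.

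In the other cases choose a maximal torus $\bT^*\le\bC$ and a Borel subgroup of $\CC^\circ(s)$ containing it, for which $\bC$ is standard, and which $F$ fixes ($d=1$) or maps to its opposite ($d=2$). Let $\varphi=(-1)^{d-1}F/q$ act on $X(\bT^*)$, the coroot lattice of $\bG$. The $3$-part of $\varphi$ lies in the Weyl group. It fixes $s$, because $\pm q$ has order prime to $3$ modulo $o$. It preserves the positive roots of $\CC^\circ(s)$, so it lies in the component group of $\CC(s)$, which is a $3'$-group. Hence $\varphi$ has order prime to $3$, and $|\Ze^\circ(\bC)^F|_3=|S|_3$.

The simply connected cover of $[\bC,\bC]$ has no $F$-fixed central element of order $3$. Indeed, such an element would come from a factor $\SL_j(\epsilon q')$ or $\mathrm E_6^\epsilon(q')$ with $3\mid q'-\epsilon$. The former has no $d$-cuspidal unipotent character. Those of the latter have $3$-defect $5$ by \cite[\S13.9]{Ca85}, so are not of central defect. Thus $\lambda_s$ has defect zero on $[\bC,\bC]^F$, and the degree formula gives $\lambda(1)_3=|L:S|_3$. It follows that $Z=S_3$ and that $b$ has defect group $Z$.

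Next, $\CC^\circ_{\bG}(Z)=\bL$ must be checked. For classical types other than ${}^3\mathrm D_4$, with $3\nmid|\Ze(G)|$, this is \cite[Proposition 13.19]{CE04}. In the other cases it suffices to span $Y(\bS)\otimes\mathbb Q$ by cocharacters $y$ with $|\langle\alpha,y\rangle|\le2$ for all roots $\alpha$. For then a root trivial on $Z$ has $\langle\alpha,y\rangle\in3\ZZ$, and so is trivial on $\bS$. Now $Y(\bS)\otimes\mathbb Q$ consists of the $\varphi$-fixed vectors orthogonal to the roots of $\bC$.

In type $\mathrm A$ with $3\mid|\Ze(G)|$, the group $\bC$ is a torus. The element $\varphi$ lies in the component group of $\CC(s)$, so it is a product of $r=n/k$ cycles of some length $k\mid o$. Hence
\begin{equation}\label{typeA}
L=\SL_n(\epsilon q)\cap\GL_k(\epsilon q)^r,\qquad 3\nmid k,\qquad m\mid r,\qquad 3\mid m.
\end{equation}
The vectors $e_i-e_j$ in $Y(\bS)=\{y\in\ZZ^r\mid\sum y_i=0\}$ are as required.

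For $\mathrm G_2$ and ${}^3\mathrm D_4$, the group $\bL$ is a torus, and coroots of long roots suffice. In the other exceptional types, $\CC^\circ(s)$ is $\bG^*$ or is of one of the following types \cite{Bo05}:
\[\begin{array}{ll}
\mathrm F_4:\ \mathrm B_4,\ \mathrm C_3\mathrm A_1,\ \mathrm A_3\mathrm A_1; &
\mathrm E_7:\ \mathrm D_6\mathrm A_1,\ \mathrm A_7,\ \mathrm E_6\mathrm T_1,\ \mathrm A_3^2\mathrm A_1,\ \mathrm D_4\mathrm A_1^2\mathrm T_1;\\
\mathrm E_6:\ \mathrm A_5\mathrm A_1; &
\mathrm E_8:\ \mathrm D_8,\ \mathrm E_7\mathrm A_1,\ \mathrm D_5\mathrm A_3,\ \mathrm A_7\mathrm A_1,\ \mathrm A_4^2.
\end{array}\]
The orbits of $\varphi$ on the simple factors have length at most $2$. Since $\bL\ne\bG$, each factor of $\bC$ is of type $\mathrm B_2$, $\mathrm D_4$ or $\mathrm E_7$, or is a $\varphi$-twisted $\mathrm A_2$ or $\mathrm A_5$. In each case the space is spanned by coroots and, in the simply laced types, sums of two orthogonal coroots. These satisfy $|\langle\alpha,y\rangle|\le2$, in the second case by the Cauchy--Schwarz inequality. (Compare the tables of \cite{En00,KM13}.)

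Finally, $\lambda$ is trivial on $Z$. Passing to $N_b/Z$ shows that some $\psi\in\Irr_0(b^N)$ lies over $\lambda$. Then $\sigma^{-1}(\psi)$ is a constituent of $R^{\bG}_{\bL}\lambda$ by Corollary~\ref{cusp}, and it lies in $b^G$ by \eqref{inB}.
\end{proof}

\subsection{The defect group}

Let $D$ be a defect group of $b^N$, so that $D/Z$ is a Sylow subgroup of $W_\lambda$. Put $\Lambda=Y(\bS)\otimes\ZZ_3$.

\begin{lm}\label{lattice}
Suppose that $Z=S_3\cong\Lambda/3^a\Lambda$ is not characteristic in $D$. Then $D/Z$ contains an element $w$ of order $3$ such that $(1+w+w^2)\Lambda\subseteq3\Lambda$ and $\Lambda=\Lambda^w\oplus\Lambda_1$, with $\Lambda_1$ a $w$-stable lattice of rank $2$.
\end{lm}
\begin{proof}
Let $Z'\neq Z$ be the image of $Z$ under an automorphism of $D$, and put $V=Z'Z/Z$. Then $[Z,V,V]=1$ and $|Z:\CC_Z(V)|\le|Z:Z\cap Z'|=|V|$. Let $w\in V$ have order $3$. On the pure sublattice $\ker(1+w+w^2)$ one has $(w-1)^2=-3w$, so $a=1$. Hence $V$ is elementary abelian, and each $(1+w+w^2)/3$ is a projector of $\Lambda$.

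These projectors give $\Lambda=\Lambda^V\oplus\Lambda_1\oplus\dots\oplus\Lambda_h$, where $V$ acts on $\Lambda_j$ through a group of order $3$ without fixed vectors. If $\Lambda_j$ has rank $2k_j$, then
\[3^{k_1+\dots+k_h}=|Z:\CC_Z(V)|\le|V|\le3^h.\]
So all $k_j=1$ and $|V|=3^h$. Take $w$ acting non-trivially on $\Lambda_1$ only.
\end{proof}

\begin{prop}\label{cases}
The group $D$ is a defect group of $B$, one has $\Ze(G)_3\le[D,D]$, and one of the following holds.
\begin{enumerate}
\item $Z$ is characteristic in $D$.
\item $G$ is $\SL_3(\epsilon q)$ with $3\mid q-\epsilon$, or $\mathrm G_2(q)$, and $D$ is a Sylow subgroup.
\item $3\mid|\Ze(G)|$, $|D:Z|=3$, and $(\bG,\bL)$ has type $(\mathrm A_{3k-1},\mathrm A_{k-1}^3)$ with $k>1$, or type $(\mathrm E_6,\mathrm D_4)$.
\end{enumerate}
\end{prop}
\begin{proof}
In case (1), $\NN_G(D)\le N$, so $D$ is a defect group of $B$ by Brauer's first main theorem.

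For $\mathrm G_2$ and ${}^3\mathrm D_4$, either $D=Z$, or $|D:Z|=3$ and $D$ is a Sylow subgroup. In the latter case for ${}^3\mathrm D_4$, an element of $D\setminus Z$ centralises a subgroup of $Z$ of order $(q^2\pm q+1)_3=3$, while $|Z|\ge27$. So $Z$ is the only abelian subgroup of index $3$.

Suppose that $\bG$ is of another type and $3\nmid|\Ze(G)|$. Give $\Lambda_G=X(\bT^*)\otimes\ZZ_3$ the invariant form for which roots have unit norm, and let $\Lambda_C$ be the sublattice spanned by the roots of $\bC$. As $\varphi$ has order prime to $3$, the discriminant group of $\Lambda_G^\varphi$ is the $\varphi$-fixed part of that of $\Lambda_G$. This is trivial because $3\nmid|\Ze(G)|$. Likewise $\Lambda_C^\varphi$ is unimodular, by the proof of Lemma~\ref{levi}. Hence so is its orthogonal complement $\Lambda$ in $\Lambda_G^\varphi$. If Lemma~\ref{lattice} applied, $\Lambda_1$ would be an orthogonal summand of $\Lambda$, and so unimodular. But a $w$-invariant form on $\Lambda_1$ is a multiple of the $\mathrm A_2$ form, so its determinant is divisible by $3$. Thus (1) holds.

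Suppose that $L$ is as in \eqref{typeA}. An element $w$ as in Lemma~\ref{lattice} is a $3$-cycle in $\mathfrak S_r$, say $(1,2,3)$. If $r>3$, then $(1+w+w^2)(e_1-e_4)\notin3\Lambda$, so (1) holds. If $r=3$, then $m=3$, and $|D|=3^{2a+1}=|\CC(s)^F|_3$ unless $D=Z$. The number $|\CC(s)^F|_3$ bounds the order of a defect group of $B$, so $D$ is one, and (2) or (3) holds.

In this type, $\mathcal E(L,s)$ is a single orbit of $3'$-length under diagonal automorphisms. So a Sylow $3$-subgroup of the relative Weyl group $\mathfrak S_m^{r/m}$ of $\CC^\circ(s)$ fixes $\lambda$. Hence $D/Z$ contains a product $w$ of $r/c$ cycles of length $c=n_3$. For $\zeta\in\Ze(G)_3$, the element of $Z$ with entries $1,\zeta,\dots,\zeta^{c-1}$ along each cycle has commutator $\zeta^{\pm1}$ with $w$. So $\Ze(G)_3\le[D,D]$.

Finally let $\bG$ have type $\mathrm E_6$ with $3\mid|\Ze(G)|$. Then $\varphi=1$. Either $\bL$ is a torus and $W_\lambda$ contains the Weyl group of type $\mathrm A_5$, or $s=1$, $\bL$ has type $\mathrm D_4$ and $W_\lambda\cong\mathfrak S_3$.

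In the first case an element $w$ as in Lemma~\ref{lattice} is conjugate to $s_\alpha s_\beta$, for adjacent simple roots $\alpha,\beta$ with a third simple root $\gamma$ adjacent to $\beta$ but not to $\alpha$. Then $(1+w+w^2)\gamma=3\gamma+\alpha+2\beta\notin3\Lambda$, so (1) holds. The computation above, in a subgroup $\SL_6$, gives $\Ze(G)_3\le[D,D]$.

In the second case (3) holds, and $D$ is a defect group of $B$ by \cite[Theorem B]{En00}. Moreover $\Ze(G)_3=\CC_Z(D)\le[Z,D]$.
\end{proof}

\subsection{The inductive condition}

In case (3) the normaliser of $D$ need not normalise $\bL$. The following result does not require $B$ to be quasi-isolated.

\begin{prop}\label{exc}
Assume Hypothesis~\ref{H}, that $B=b^G$ and $b^N$ have a common defect group $D$, and that Proposition~\ref{cases}(3) holds. Then there is a good bijection from $B$ to $B_D$.
\end{prop}
\begin{proof}
Here $\bS=\Ze^\circ(\bL)$ has rank $2$. An element $w\in D\setminus Z$ permutes the three factors of $[\bL,\bL]$ cyclically, or induces an outer automorphism of order $3$ of $\mathrm D_4$. So $\mathbf K=\CC^\circ_{\bG}(D)=\CC^\circ_{\bL}(w)$ is a diagonal $\SL_k$, or has type $\mathrm G_2$ or $\mathrm A_2$. In each case its centraliser in $[\bL,\bL]$ is finite.

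Put $\bH=\CC^\circ_{\bG}(\mathbf K)$. Centralisers and normal subgroups of completely reducible subgroups are completely reducible \cite[Theorem 3.10, Corollary 3.17]{BMR05}, so $\bH$ is reductive. It has $\bS$ as a maximal torus, and it is normalised by $\NN_{\bA}(D)$.

If $D\not\le\bH$, then $\NN_{\bA}(D)$ normalises $Z=D\cap\bH$, and Theorem~\ref{main} gives the result. Otherwise $\bH$ has rank $2$, its Weyl group contains $w$, and its centre contains $\Ze(G)_3$. So $H\cong\SL_3(\epsilon q)$ with $3\mid q-\epsilon$, and $D$ is a Sylow subgroup of $H$.

Put $M=\NN_G(\bH)\ge\NN_G(D)$, and let $B_0$ be the Brauer correspondent of $b^N$ in $\NN_N(D)$. The blocks $B_0^{N\cap M}$ and $B_M=B_0^M$ have defect group $D$. The first covers a block of $\CC_M(Z)$ with defect group $D\cap L=Z$. Automorphisms in $\NN_{\bA}(\bH)$ that centralise $H$ act on $\bH$ as powers of $F$. So Theorem~\ref{main} applies both to $(\bG,\bL,X=G)$ and to $(\bH,\bS,X=M)$. It gives good bijections from $B$ to $B_0$ and from $B_M$ to $B_0$. Cancelling gives one from $B$ to $B_M$.

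The block $B_M$ covers the principal block of $H$. That block has a good bijection to its Brauer correspondent, by Lemma~\ref{twist}(1), or trivially if $H=\SU_3(2)$, where $D$ is normal. Going up gives a good bijection from $B_M$ to $B_D$.
\end{proof}

\begin{thm}\label{qigood}
Every strictly quasi-isolated $3$-block of $G$ is AM-good.
\end{thm}
\begin{proof}
In case (1) of Proposition~\ref{cases} apply Theorem~\ref{main}, and in case (3) apply Proposition~\ref{exc}. Then use Lemma~\ref{strong}. In case (2), $\CC_G(D)\le D$ and $[\Out(G),\Out(G)]$ is a $3$-group, so Lemma~\ref{twist}(1) applies.
\end{proof}

\section{The remaining simple groups}\label{rest}

\subsection{The large Ree groups}

\begin{prop}\label{ree}
The groups ${}^2\mathrm F_4(q^2)'$ satisfy the iAM condition for the prime $3$.
\end{prop}
\begin{proof}
The Schur multiplier is trivial, the outer automorphism group is cyclic, and a Sylow $3$-subgroup contains its centraliser. So Lemma~\ref{twist}(1) covers the principal block. All other blocks of the Tits group have defect zero. Let $q^2>2$, and let $B$ be a non-principal block of $G={}^2\mathrm F_4(q^2)$. Blocks of cyclic defect are covered by \cite{KS16}.

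The centraliser of an element of order $3$ is $\SU_3(q^2)$. So a non-cyclic defect group of $B$ is $D=T_3$, where $T\cong C_{q^2+1}^2$ and $\CC_G(D)=T$. Then $B$ corresponds to a non-trivial $3'$-character $\theta$ of $T$. The dual semisimple element has centraliser $T$ or $\mathrm{GU}_2(q^2)$, and $\Irr(B)$ consists of the constituents of the $R_{\bT}^{\bG}(\theta\omega)$ for $\omega\in\Irr(D)$; see \cite{Ma90}.

The stabiliser of $\theta\omega$ in $\NN_G(T)/T$ has order $1$ or $2$. This order is both the number of constituents of $R_{\bT}^{\bG}(\theta\omega)$ and the number of characters of $\NN_G(T)$ over $\theta\omega$. Since $|\Out(G)|$ is odd, no automorphism swaps the two members of such a pair. So there is an equivariant bijection, and Lemma~\ref{twist}(2) applies.
\end{proof}

\subsection{Exceptional Schur multipliers}

Leave aside groups which are also alternating or of Lie type in characteristic $3$, and those with cyclic Sylow $3$-subgroups. The remaining simple groups $\ol G$ of Lie type with exceptional multiplier are listed below, with their insoluble centralisers of elements of order $3$ \cite{Atlas}.
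\[\begin{array}{l|l}
\mathrm L_3(4)&\text{none}\\
\mathrm G_2(4)&\SL_3(4),\quad 3\times\mathfrak A_5\\
\Sp_6(2)&3\times\mathfrak S_6\\
\mathrm O_8^+(2)&3\times\mathrm U_4(2)\quad\text{(three classes, permuted by triality)}\\
\mathrm U_6(2)&3\times\mathrm U_4(2)\\
\mathrm F_4(2)&3\times\Sp_6(2)\quad\text{(two classes)}\\
{}^2\mathrm E_6(2)&3\times\mathrm U_6(2),\quad(3\times\mathrm O_8^+(2)){:}3
\end{array}\]
Every other centraliser of an element of order $3$ has a self-centralising normal $3$-subgroup. Each of these centralisers, soluble or not, contains a conjugate of the image $\ol T$ of a Sylow $\Phi_d$-torus. Both $\ol T$ and its centraliser are $3$-groups. Let $X$ be the universal cover, $B$ a $3$-block of $X$, and $\ol D\le\ol G$ the image of a defect group $D$.

\begin{lm}\label{small}
Either $D$ is a Sylow subgroup and $\CC_X(D)\le D\Ze(X)$, or $|\ol D|\le9$. In the second case $|\ol D|\le3$ unless $\ol G$ is $\mathrm F_4(2)$ or ${}^2\mathrm E_6(2)$.
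\end{lm}
\begin{proof}
Suppose that $\ol D$ contains a conjugate of $\ol T$. Then all $3'$-elements of $\CC_X(D)$ are central in $X$. So the root of $B$ in $D\CC_X(D)$ is $\NN_X(D)$-invariant, and the first alternative holds.

Otherwise, if $\ol D\neq1$, let $z\in\Ze(\ol D)$ have order $3$. Then $\ol D$ comes from a block of the preimage of $\CC_{\ol G}(z)$. So this centraliser appears in the table, and $\ol D$ does not contain a Sylow subgroup of its insoluble composition factor. All $3$-blocks of covers of $\mathfrak A_5$, $\mathfrak A_6$, $\mathrm L_3(4)$ and $\mathrm U_4(2)$ have maximal or central defect. This settles the first five rows, and these in turn settle the last two. For $(3\times\mathrm O_8^+(2)){:}3$, note that no block of $\mathrm O_8^+(2)$, or of a cover, with defect group of order $3$ is invariant under triality.
\end{proof}

\begin{prop}\label{covers}
The groups in the table satisfy the iAM condition for the prime $3$.
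\end{prop}
\begin{proof}
In all cases $[\Out(X),\Out(X)]$ is a $3$-group, so Lemma~\ref{twist}(1) covers the first alternative of Lemma~\ref{small}. Assume that $1<|\ol D|\le9$. Then $\ol G\ne\mathrm L_3(4)$ and $\Out(X)\le\mathfrak S_3$. By Lemma~\ref{twist}(2) it suffices to find an equivariant bijection preserving central characters.

Let $\ol B$ be the block of $X/\Ze(X)_3$ dominated by $B$. As $\ol D$ is abelian, all its characters have height zero \cite{KM13}. The blockwise Alperin weight conjecture for blocks with defect group $\ol D$ implies that $\ol B$ and its Brauer correspondent have equally many characters \cite{KR89}. That conjecture holds by Dade's theory if $\ol D$ is cyclic, and by \cite{OAI26} in general. The same count applies to the extension of $X/\Ze(X)_3$ by a $2$-element of $\Aut(X)_{B,D}$. So such an element has equally many fixed points on both sides.

If $D$ is non-abelian, then $[D,D]=\Ze(X)_3$, and no height zero character on either side is non-trivial on $\Ze(X)_3$. If $D$ is abelian, the count applies to $B$ itself. When $\Ze(X)_3\neq1$, the additional characters are divided equally between its two non-trivial characters, by Galois conjugation, and outer involutions swap these two. This gives the bijection, unless $B$ is stable under an outer automorphism $\delta$ of order $3$.

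In that case $\ol G$ is $\mathrm U_6(2)$ or ${}^2\mathrm E_6(2)$, and $\delta$ is diagonal. As $\delta$ permutes the three central involutions of $X$, the block $B$ is a block of the simply connected group $G$. By the proof of Lemma~\ref{small}, either $D=\Ze(\bL)^F$ for a $2$-split Levi subgroup $\bL$ of type $\mathrm A_3$, $\mathrm A_5$ or $\mathrm D_4$, or $D=\Ze(\bL)^F.3$ is non-abelian and $\bL$ has type $\mathrm D_4$. In the latter case Proposition~\ref{exc} and Lemma~\ref{strong} apply.

In the former case choose $\delta$ to be a $3$-element induced by $\bL$, so that it centralises $D$. It fixes a root of $B$ in $L$. Indeed, for types $\mathrm A_3$ and $\mathrm A_5$ the group $N/L$ is a $2$-group, and for type $\mathrm D_4$ the automorphism $\delta$ is inner on $L$. So the block of $G\langle\delta\rangle$ covering $B$ has abelian defect groups. By \cite{KM13} its characters have height zero, so $\delta$ fixes every character of $B$. The same holds for $B_D$. Hence the bijection found above is equivariant.
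\end{proof}

\subsection{The proof of Theorem~\ref{thmA}}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The iAM condition for the prime $3$ holds for alternating groups and groups of Lie type in characteristic $3$ by \cite{Sp13}, for sporadic groups by \cite{Bre}, and for groups with cyclic Sylow $3$-subgroups by \cite{KS16}. Suzuki groups have order prime to $3$. Propositions~\ref{ree} and~\ref{covers} cover the large Ree groups and the remaining groups with exceptional multiplier.

Every other simple group has a universal cover $\bG^F$, with $\bG$ simple and simply connected in characteristic $p\ne3$ and $F$ a Frobenius endomorphism. By Ruhstorfer's reduction \cite[Theorem C]{Ru22a}, it satisfies the iAM condition provided that two things hold for all quasi-simple groups of this form in characteristic $p$. First, their strictly quasi-isolated $3$-blocks must be AM-good, which is Theorem~\ref{qigood}. Second, they must satisfy the condition $A(\infty)$ on stabilisers and extensions of characters. This has been proved in all types by Cabanes and Sp\"ath, the last case being type $\mathrm D$ \cite{Sp25}; see \cite{CS24}.

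The Alperin--McKay conjecture for the prime $3$ now follows from \cite[Theorem C]{Sp13}.
\end{proof}

\end{document}
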